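\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\M}{\mathscr{M}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sho}{\mathcal{O}}
\newcommand{\tS}{\widetilde S}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bg}{\mathbb{G}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
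\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Sp}{Sp}

\title{\textbf{Unirationality of the Moduli Spaces of\\ K3 Surfaces of Genus 23 and 25}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the moduli spaces $\M_{23}$ and $\M_{25}$ of primitively polarized K3 surfaces are unirational. The largest genus for which this is established in the literature is $22$. We also prove that the universal K3 surface of genus $23$ is unirational, which gives O'Grady's generalized Franchetta conjecture in that genus. In place of a Mukai model, we attach to a K3 surface with auxiliary data a singular Calabi--Yau threefold on which it moves in a pencil. This threefold is cut out by four quadrics in $\bp^7$ for genus $23$, and by two degeneracy conditions in $\LG(5,10)$ for genus $25$. Using Borcherds products, we show that the pencils meet a unirational Noether--Lefschetz divisor, from which they sweep out the moduli space.
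\end{abstract}

\section{Introduction and main results}

\subsection{Historical background}

Let $\M_g$ be the moduli space of complex K3 surfaces with a primitive polarization of degree $2g-2$. It is unirational when the general such surface can be written down in terms of free parameters, and it is a basic question how far in $g$ this is possible. Gritsenko, Hulek and Sankaran \cite{GHS} proved that $\M_g$ is of general type for $g\ge63$, and that $\M_{41}$ already has nonnegative Kodaira dimension.

Beyond the classical range $g\le5$, unirationality has been obtained mainly by two methods. The first is Mukai's description of K3 surfaces by sections of vector bundles; his work covers $g\le13$ and $g=16,18,20$ (see \cite{Mukai} and the references in \cite{Ma}). Meng recently added $g=21$ \cite{Meng21} and $g=15$ \cite{Meng15}, using quiver moduli spaces as ambient varieties. The second method passes through special cubic fourfolds, and gives $g=14$ \cite{Nuer,FV14} and $g=22$ \cite{FV22}. To our knowledge, no case with $g>22$ appears in the literature.

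This article introduces a third method. A Mukai model requires enough equations to cut out the surface. We only ask for equations cutting out a \emph{threefold} with trivial canonical class. The surface then moves in a pencil, which is a rational curve in $\M_g$. Rational curves alone give only uniruledness. Ours, however, are determined by the surface and two auxiliary points, so they define a conic bundle, and a conic bundle can be parametrized starting from a multisection.

\subsection{Setup and statement of main results}

\begin{thm}\label{thm:main}
The moduli spaces $\M_{23}$ and $\M_{25}$ are unirational. Moreover, the universal K3 surface of genus $23$ is unirational.
\end{thm}

O'Grady's generalized Franchetta conjecture \cite[Section 5]{OG} holds in genus $g$ as soon as the universal K3 surface of genus $g$ is rationally connected, by a theorem of Lu \cite[Theorem 1.2]{Lu}. It therefore holds for $g=23$.

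The geometry behind Theorem \ref{thm:main} is contained in the next two statements.

\begin{thm}[= Propositions \ref{prop:smooth23}, \ref{prop:moves23} and \ref{prop:ruling23}]\label{thm:23}
Let $(S,h)$ be a very general K3 surface of genus $23$, and let $\tS$ be its blow-up at two very general points $x,y$. The class $h-5E_x-E_y$ embeds $\tS$ in $\bp^7$ with degree $18$. The image lies on a complete intersection of four quadrics, and moves on it in a pencil with varying moduli. These pencils are the fibres of a rational fibration of the moduli space of two-pointed K3 surfaces of genus $23$.
\end{thm}

In genus $25$ we use a spherical bundle and a family of isotropic bundles, as in \cite{Meng21}. Let $F$ be the stable bundle with Mukai vector $(5,h,5)$, and let $S'=M_S(4,h,6)$.

\begin{thm}[= Propositions \ref{prop:isotropic}, \ref{prop:transversal} and \ref{prop:moves25}]\label{thm:25}
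The bundle $F$ embeds a very general K3 surface $S$ of genus $25$ in $\LG(5,10)$. Every $y\in S'$ defines a degeneracy locus $\Sigma_y\supset S$ of expected codimension $6$. For very general $y_1,y_2$, the component of $\Sigma_{y_1}\cap\Sigma_{y_2}$ through $S$ is a threefold, on which $S$ moves in a rational pencil with varying moduli.
\end{thm}

Two difficulties have to be overcome.
\begin{itemize}
\item The threefolds are determined by $S$, so they are not general members of any linear system. We do not determine their singularities. Instead we show that a pencil with constant moduli would produce a group action, and we exclude such actions.
\item We need a multisection that can be parametrized. We find it by restricting quasi-pullbacks of the Borcherds form $\Phi_{12}$ to the pencils (Proposition \ref{prop:count}). In \cite{GHS,Ma} these forms serve to obstruct unirationality; here they help to prove it.
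\end{itemize}

The interpretation of modular forms as canonical forms on moduli of pointed K3 surfaces is due to Ma \cite{Ma}. Calabi--Yau threefolds swept out by pencils appear in the work of Gross and Popescu \cite{GP} on moduli of abelian surfaces. The use of elliptic fibrations to produce dense sets of rational points is standard, see \cite{BT}. We do not obtain Mukai models, and we do not determine the largest $g$ for which $\M_g$ is unirational.

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects facts on quasi-pullbacks and residues. Section \ref{sec:pencils} explains how to pass from pencils to unirationality. Sections \ref{sec:23} and \ref{sec:25} treat the genera $23$ and $25$, and are independent of each other.

\section{Preliminaries on quasi-pullbacks and residues}\label{sec:prelim}

We use standard facts on K3 surfaces and their moduli spaces of sheaves as in \cite{Huy}. In particular, a K3 surface of Picard rank one and degree greater than $2$ has no nontrivial automorphism. A rational form on a normal variety \emph{has no zeros} if its order along every prime divisor is at most $0$.

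\subsection{Quasi-pullbacks of the Borcherds form}

Let $g\in\{23,25\}$ and $L=2U\oplus2E_8(-1)\oplus\langle2-2g\rangle$. From now on we allow rational double points. Thus $\M_g=\Gamma\backslash\cD$, where $\cD$ is the period domain and $\Gamma$ is the stable orthogonal group of $L$. The mirrors of the $(-2)$-vectors map onto the \emph{nodal divisor} $\N\subset\M_g$.

Let $\lambda$ be the Hodge $\bq$-line bundle, which is ample on the Baily--Borel compactification. After pullback to a smooth variety, a rational section $s$ of $\lambda$ has an order $\nu\in\bq$ along each prime divisor $\{w=0\}$. Its Hodge norm behaves like $|w|^\nu$, up to a power of $\log|w|$.

A primitive vector $l\in E_8$ with $l^2=2g-2$ embeds $L$ in $II_{2,26}$, with orthogonal complement $l^\perp(-1)$. The quasi-pullback $\Phi_l$ of the Borcherds form \cite{Bor,BKPS,GHS} is a modular form for $\Gamma$ with character $\det$ and weight
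\[
k=12+\tfrac12\#\{\text{roots of }l^\perp\}.
\]
Its divisor on $\cD$ is the sum of the hyperplane sections cut out by the pairs of roots of $II_{2,26}$ not in $l^\perp$. In geometric terms, $\Phi_l$ vanishes at $(S,h)$ if and only if
\begin{equation}\label{eq:zeros}
\beta^2=v^2-2\quad\text{and}\quad\beta\cdot h=v\cdot l\qquad\text{for some }\beta\in\Pic(S)\setminus\bz h\text{ and }v\in E_8 .
\end{equation}
Since $g-1$ is even, the $(-2)$-vectors are primitive in $L^*$. So $\Phi_l$ has a simple zero along their mirrors.

By \cite[Theorem 2.1]{GHS} and \cite[Appendix]{Ma18}, there is a projective toroidal compactification $\overline\M_g$ with canonical finite quotient singularities and no branch divisor in the boundary $\Delta$. Writing $R$ for the branch divisor of $\cD\to\M_g$, we have $K_{\overline\M_g}=19\lambda-\frac12R-\Delta$, and the pair $(\overline\M_g,\frac12R+\Delta)$ is log canonical.

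\begin{lemma}\label{lem:cusp}
Suppose that $l^\perp$ has at least $4$ and fewer than $112$ roots. Then $\Phi_l$, viewed as a section of $K_{\overline\M_g}+(k-19)\lambda$, has an effective divisor whose support contains $\Delta$.
\end{lemma}

\begin{proof}
The argument for $R$ is that of \cite{GHS}. A ramification hyperplane is a mirror, or is defined by a $2$-elementary sublattice of determinant $1$ or $4$. The complement of such a sublattice in $II_{2,26}$ is $E_8$, $E_7\oplus A_1$ or $D_8$, which has more roots than $l^\perp$. So $\Phi_l$ vanishes on $R$.

It remains to show that $\Phi_l$ has order at least $2$ along each boundary divisor. Such a divisor is given by a translation in $\Gamma$. Since $\Gamma$ extends to $II_{2,26}$, acting trivially on $l^\perp$, the translation vector $y$ lies in the closed positive cone of $II_{1,25}$ and is orthogonal to $l^\perp$.

The Fourier exponents of $\Phi_{12}$ are positive multiples of isotropic vectors $w$ for which $w^\perp/w$ is the Leech lattice. If $w\cdot y=0$, then $y$ is proportional to $w$ and $y^\perp$ has no roots. If $w\cdot y=1$, then $w,y$ span a copy of $U$ whose complement is the Leech lattice, and $y^\perp$ has at most two roots. Hence $w\cdot y\ge2$.
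\end{proof}

\subsection{Residues}

\begin{lemma}\label{lem:residue}
Let $f_1,\dots,f_c$ be regular functions on a Gorenstein variety $P$. Let $Z$ be a component of codimension $c$ of their zero scheme, along which $P$ and the zero scheme are generically smooth. Then the residue of a generator of $\omega_P$ with respect to the $f_i$ has no zeros on the normalization $Z^\nu$.
\end{lemma}

\begin{proof}
Fix a prime divisor of $Z^\nu$, and complete the $f_i$ to local generators of the ideal of $Z$. The residue is inversely proportional to $df_1\wedge\dots\wedge df_c$. Replacing the $f_i$ by $c$ general linear combinations of the generators therefore does not decrease its order. The new zero scheme $Y$ is Gorenstein of pure codimension $c$, and the residue generates $\omega_Y$. The trace map $\omega_{Z^\nu}\to\omega_Y$ shows that a local generator of $\omega_{Z^\nu}$ is a regular multiple of the residue.
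\end{proof}

\section{Calabi--Yau pencils and horizontal divisors}\label{sec:pencils}

In this section $\cS$ is a family of K3 surfaces over a dense open subset of $\M_g$: the universal surface if $g=23$, and the family of the surfaces $M_S(4,h,6)$ if $g=25$. In both cases its Hodge bundle is $\lambda$. Let $\cS^2$ be its fibre square. Over the open part, the canonical bundle of $\cS^2$ is $\lambda^{21}$ twisted by $\det$.

Near each point of $\cD$, the pullback of $\cS$ is bimeromorphic to a smooth proper family $\widetilde\cS$ of K3 surfaces. This gives a meaning to $\cS|_D$ and $\cS^2|_D$ when $D$ is the nodal divisor or a prime divisor not contained in $R$.

\subsection{Calabi--Yau pencils}

\begin{definition}
A \emph{Calabi--Yau pencil} is a rational map $\bp^1\dashrightarrow\cS^2$, nonconstant in $\M_g$, such that $\lambda\otimes\omega_{\bp^1}$ has a rational section $\theta$ of order $-b_p\le0$ at every point $p\in\bp^1$. A \emph{ruling} of $\cS^2$ is a rational map $\pi$ whose general fibre is the image of a Calabi--Yau pencil. A prime divisor $D\subset\M_g$ is \emph{horizontal} if $\cS^2|_D$ dominates the base of $\pi$.
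\end{definition}

On a Calabi--Yau pencil we have
\begin{equation}\label{eq:degree}
0<\deg\lambda=2-\textstyle\sum_pb_p\le2 .
\end{equation}

\begin{lemma}\label{lem:CY}
Let $Z$ be a normal projective threefold with a nonzero rational $3$-form $\Omega$ without zeros. Let $Z\dashrightarrow B$ be a dominant map to a smooth projective curve. Suppose that the general fibre is birational to a K3 surface of genus $g$ on which $\Omega/dt$ is holomorphic, and that the moduli of the fibres vary. Then $B\simeq\bp^1$, and $\theta=(\Omega/dt)\otimes dt$ has order at most $0$ everywhere.
\end{lemma}

\begin{proof}
The fibres are algebraically equivalent effective divisors on $Z$, so each of them has a divisorial component. At a general point of such a component, write $t=z^m$ and $\Omega=\psi^{-1}dz\wedge du\wedge dw$ with $\psi$ holomorphic. The Hodge norm of $\Omega/dt=du\wedge dw/(m\psi z^{m-1})$ is then bounded below as $t\to0$, which proves the last assertion. It follows that $0<\deg\lambda\le2-2g(B)$.
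\end{proof}

\subsection{Restricting a quasi-pullback to a pencil}

Fix a form $\Phi=\Phi_l$ as in Lemma \ref{lem:cusp}, of weight $21+\varepsilon$ with $\varepsilon\ge1$.

\begin{lemma}\label{lem:effective}
Let $X$ be a smooth projective variety with a dominant generically finite map to $\cS^2$, inducing a morphism to $\overline\M_g$. Let $d_B$ be the order along a prime divisor $B$ of $\Phi$, viewed as a section of $K_X+\varepsilon\lambda$. Then $d_B\ge0$ and $d_B\ge\ord_B\Phi-1$. Moreover $d_B>0$ if $B$ maps to $\Delta$.
\end{lemma}

\begin{proof}
This is clear if $B$ dominates $\M_g$. Otherwise $B$ dominates a divisor $B'=\{w=0\}$ on a resolution of $\overline\M_g$, with ramification index $m$ say. By Lemma \ref{lem:cusp} and the properties of $\overline\M_g$, the three assertions hold for the order $d_{B'}$ of $\Phi$ as a section of $K+(\varepsilon+2)\lambda$.

Let $\alpha$ be a local top form on the base with a simple pole along $B'$. Let $s$ be a section of $\lambda$ of order $\nu$ along $B'$, and let $s_1,s_2$ be the corresponding relative $2$-forms on the two factors. By Fubini's theorem, $|w|^{\eta-2\nu}\alpha\wedge s_1\wedge s_2$ is square integrable for every $\eta>0$. Hence $\alpha\wedge s_1\wedge s_2$ has order at least $2m\nu-1$ along $B$. This means that $d_B+1\ge m(d_{B'}+1)$, and the assertions follow.
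\end{proof}

\begin{proposition}\label{prop:count}
Let $C$ be a general pencil of a ruling of $\cS^2$. There are integers $n_p\ge0$, for $p\in C$, with $\sum_pn_p=2\varepsilon-2$ and with the following properties.
\begin{enumerate}[(i)]
\item We have $\varepsilon b_p\le n_p$ and $\ord_p\Phi\le n_p+1$.
\item If $n_p=0$, then $p$ maps to $\M_g$. If moreover $p$ maps to a prime divisor $D$, fixed independently of $C$, then $D$ is horizontal. In that case either $\Phi(p)\ne0$, or $D=\N$ and every quasi-pullback has order $\frac12$ at $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
The parametrized pencils form a variety $X$ as in Lemma \ref{lem:effective}, with a fibration whose general fibre is $C$. Let $d_p$ be the order at $p$ of $\Phi$ as a section of $(K_X+\varepsilon\lambda)|_C$. The quotient $\Phi/\theta^\varepsilon$ is a rational section of the line bundle $\omega_C^{1-\varepsilon}$, of order $n_p:=d_p+\varepsilon b_p$. Together with Lemma \ref{lem:effective}, this gives everything up to (i).

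Suppose that $n_p=0$, so that $d_p=b_p=0$. Then $p$ does not map to $\Delta$. If it maps to $D$, it is a general point of a divisor $B=\{z=0\}$ lying over $D$ and transversal to $C$. The local monodromy $\gamma\in\Gamma$ around $B$ has finite order $m$. After the base change $z=u^m$, we obtain a holomorphic map $f$ to $\widetilde\cS^2$, and
\begin{equation}\label{eq:jac}
m=m(d_p+1)=\ord_u(\Phi\circ f)+\ord_u\operatorname{Jac}(f)+1 .
\end{equation}

As $b_p=0$, the element $\gamma$ acts trivially on the fibre of $\lambda$ at the limit period. So its eigenvalues $e^{2\pi ia_j}$ on the tangent space of $\cD$, with $0\le a_j<1$, satisfy $\sum a_j=c/2$, where $c$ is the rank of $\gamma-1$. The corresponding eigencoordinates vanish to order at least $ma_j$ along $u=0$. Therefore $\ord_u\operatorname{Jac}(f)+1\ge mc/2$, and $c\le2$.

Suppose that $c>0$. Then the coinvariant lattice of $\gamma$ contains a $(-2)$-vector. Indeed, otherwise $\gamma$ would be induced by a symplectic automorphism, and then $c\ge8$ by Nikulin's theorem \cite[Chapter 15]{Huy}. Thus $\Phi\circ f$ vanishes along $u=0$. Now \eqref{eq:jac} forces $c=1$, $m=2$ and $\ord_u\operatorname{Jac}(f)=0$.

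If $c=0$, then $m=1$ and both orders in \eqref{eq:jac} vanish. In either case $f$ is a local isomorphism. So $B$ dominates $\cS^2|_D$, and (ii) follows.
\end{proof}

\begin{lemma}\label{lem:sweep}
Let $D$ be horizontal for a ruling of $\cS^2$. Suppose that the unirational subvarieties of $\cS^2|_D$ dominating $D$ have a Zariski dense union. Then $\M_g$ is unirational. If these subvarieties dominate $\cS|_D$ by the first projection, then $\cS$ is unirational. If the ruling is invariant under the exchange of the factors, then the first assertion also holds with the symmetric square in place of $\cS^2|_D$.
\end{lemma}

\begin{proof}
After base change to $\cS^2|_D$, the ruling acquires a section. This gives a dominant rational map $\cS^2|_D\times\bp^1\dashrightarrow\cS^2$ which restricts to the inclusion at $0\in\bp^1$. Let $T$ be one of the given subvarieties, outside a suitable proper closed subset. The closure of the image of $T\times\bp^1$ in $\M_g$ is irreducible and strictly contains $D$, so it is $\M_g$. The other assertions are proved in the same way.
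\end{proof}

\section{Genus 23 and intersections of four quadrics}\label{sec:23}

Let $(S,h)$ be very general with $h^2=44$, and let $\tS$ be the blow-up of two very general points $x,y$. Put
\[
H=h-5E_x-E_y,\qquad K=K_{\tS}=E_x+E_y,\qquad V=H^0(\tS,H).
\]
Then $H^2=18$, $H\cdot K=6$, $K^2=-2$ and $c_2(\tS)=26$. We call the coefficient of $h$ in a divisor class its \emph{$h$-degree}. A class with two independent sections has positive $h$-degree. So $H$ is not the sum of two such classes, and therefore
\begin{equation}\label{eq:rank}
\text{every nonzero quadratic relation among the elements of $V$ has rank at least $5$.}
\end{equation}

\subsection{The embedding in $\bp^7$}

\begin{lemma}\label{lem:embedding}
The class $H$ is very ample, $h^0(H)=8$ and $h^0(2H)=32$. Moreover $V=V'\oplus V''$, where $V'=H^0(H-E_x)$ has dimension $2$ and $V''=H^0(H-E_y)$ has dimension $6$.
\end{lemma}

\begin{proof}
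We use Reider's method. We claim that $H^1(I_\xi(K+M))=0$ in the following two cases:
\begin{enumerate}[(a)]
\item $M=h-6E_x-2E_y$ and $\length\xi\le2$;
\item $M=h-7E_x$ and $\xi=\emptyset$, on the blow-up of $x$ alone.
\end{enumerate}
In both cases $4\length\xi-M^2<6$. If the claim fails, a minimal $\xi$ gives a nonsplit extension $0\to\sho\to\cV\to I_\xi(M)\to0$ with $\cV$ locally free.

Suppose that $\cV$ has no line subbundle of positive $h$-degree. Away from the exceptional curves it then agrees with a stable bundle on $S$. So $\Hom(\cV,\cV)$ and $\Hom(\cV,\cV(K))$ have dimension at most one. This contradicts $\chi(\cV,\cV)=8+M^2-4\length\xi>2$.

Hence $\cV$ has a saturated line subbundle of positive $h$-degree. It has the form $M-D$, with $D$ nonzero, effective and exceptional. But then $\length\xi\ge(M-D)\cdot D\ge3$, which proves the claim.

Case (a) shows that $H$ is very ample, with $h^1(H)=0$ and $h^0(H)=8$. A smooth curve in $|H|$ has genus $13$, so $2H$ is nonspecial on it. Hence $h^1(2H)=0$ and $h^0(2H)=32$. Case (b) shows that $|h-6E_x|$ is a net. It has $h$-degree one, so it is not composed with a pencil. Since $y$ is general, $h^0(H-E_x)=2$ and $h^0(H-E_x-E_y)=0$. Finally, $E_y$ is a line, so $\dim V''=6$.
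\end{proof}

Thus the space $W$ of quadrics containing $\tS\subset\bp^7$ has dimension at least $36-32=4$.

\subsection{The quadrics containing the surface}

\begin{lemma}\label{lem:pfaffian}
Let $\mu:\Lambda^2\bc^5\to V$ be a skew matrix of linear forms whose $4\times4$ Pfaffians vanish on $\tS$. Then $\ker\mu$ contains a nonzero decomposable vector.
\end{lemma}

\begin{proof}
Otherwise $\ker\mu$ has dimension $2$ or $3$, and it cuts out a smooth linear section $X$ of $\Gr(2,5)$.

If the dimension is $3$, a projection of $\tS$ from a point is a surface in the quintic del Pezzo threefold. Its degree is divisible by $5$ and divides $17$ or $18$, which is absurd.

If the dimension is $2$, then $\tS$ is embedded in the quintic del Pezzo fourfold. There $c_1(X)=3H$, $c_2(X)=4\sigma_2+5\sigma_{1,1}$, $\sigma_2^2=2$ and $\sigma_2\sigma_{1,1}=\sigma_{1,1}^2=1$. With $a=\sigma_{1,1}\cdot\tS$, the self-intersection formula reads
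\[
a^2+(18-2a)^2=c_2(X)\cdot\tS+3H\cdot K+K^2-c_2(\tS)=62+a .
\]
This equation has discriminant $89$, so it has no integer solution.
\end{proof}

\begin{lemma}\label{lem:ci}
Any three independent quadrics of $W$ define an integral complete intersection. Consequently, any four define a complete intersection.
\end{lemma}

\begin{proof}
The coordinate ring of a quadric of rank at least $5$ is factorial. By \eqref{eq:rank}, two independent quadrics of $W$ therefore generate a prime ideal. So three quadrics $Q_1,Q_2,Q_3$ define a fourfold of degree $8$. If it is not integral, it has a component $X$ of degree at most $4$. We distinguish cases according to the span of $X$.

\emph{$X$ spans $\bp^7$ or $\bp^5$.} In the first case $X$ has minimal degree. Its quadrics are parametrized by $\Lambda^2\bc^4$ or $\Sym^2\bc^3$, and every net of them contains one of rank at most $4$. In the second case some quadric of the net contains the $\bp^5$. Both cases contradict \eqref{eq:rank}.

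\emph{$X$ spans a hyperplane $\{\ell=0\}$.} Then $X$ is a cubic scroll. We may write $Q_k=a_ib_j-a_jb_i+\ell m_k$, for $(i,j,k)$ a cyclic permutation of $(1,2,3)$. Since $\sum a_kQ_k=\ell\sum a_km_k$, the quadric $\sum a_km_k$ lies in $W$, and so does $\sum b_km_k$. These five quadrics are the Pfaffians of a skew matrix.

By Lemma \ref{lem:pfaffian}, an off-diagonal entry of this matrix vanishes in a suitable basis. In that basis three of the Pfaffians have rank at most $4$, so they are zero. This contradicts the independence of the $Q_k$.

\emph{$X=\{\ell_1=\ell_2=\ell_3=0\}$.} Write $Q_j=\sum_i\ell_im_{ij}$, and let $\cV$ be the kernel of $(\ell_i):\sho(H)^{3}\to\sho(2H)$. This rank two bundle on $\tS$ has six independent sections, namely the Koszul syzygies and the columns of $(m_{ij})$. No two independent sections are generically proportional. Indeed, they would give a line subbundle of positive $h$-degree, and hence a linear relation among the $\ell_i$.

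Since $h^0(H-E_x)=2$, the fixed part of the net $(\ell_i)$ is $jE_y$ for some $j\ge0$. Then $\det\cV=H+jE_y$ has degree $1-j$ on $E_y$. If $j>0$, replace $\cV$ by the kernel of its map to a summand of smallest degree of $\cV|_{E_y}$. This lowers $j$ by one. It loses no section if $j\ge2$, and at most one if $j=1$. We reach a bundle with determinant $H$ and five independent sections, whose wedge products contradict Lemma \ref{lem:pfaffian}.
\end{proof}

Let $Y$ be the threefold defined by a general four-dimensional subspace $W_0\subset W$. It is Gorenstein of degree $16$, with $\omega_Y\simeq\sho_Y$ and $H^1(\sho_Y)=0$.

Let $Z$ be a component of $Y$ containing $\tS$, with its reduced structure. A general curve section of $Y$ has arithmetic genus $17$, so a curve section of $Z$ cannot have $18$ singular points. Thus $Z$ is smooth at the generic point of $\tS$. Since $\deg\tS>\deg Z$, no nonzero section of $H$ on $Z^\nu$ vanishes on $\tS$, and we get
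\begin{equation}\label{eq:linnormal}
H^0(Z^\nu,H)=V .
\end{equation}

\begin{proposition}\label{prop:smooth23}
The threefold $Y$ is smooth at the generic point of $\tS$.
\end{proposition}

\begin{proof}
Otherwise we can choose $Z$ of degree $e\le8$ such that either $Y$ is nonreduced along $Z$, or another component contains $\tS$. Let $\widetilde Z$ be a resolution of $Z$, and let $T\supset C$ be general surface and curve sections of $\widetilde Z$. Castelnuovo's bound gives $g(C)\le e-5$. Hence $K_T\cdot H\le e-12\le-4$, and $T$ is birationally ruled.

We claim that the irregularity $q(\widetilde Z)=q(T)$ is zero. If not, the Albanese map contracts $\tS$, so the fibres of the ruling of $T$ have degree $n\ge18$. Blow $T$ down to a geometrically ruled surface, and let $m_i\in[0,n]$ be the multiplicities of $H$. Then
\[
nK_T\cdot H=-e+\textstyle\sum_im_i(n-m_i)+n^2(2q-2)\ge-8 ,
\]
which is a contradiction.

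By the claim and \eqref{eq:linnormal}, all sections of $H$ on $\widetilde Z$, $T$ and $C$ are linear forms. In particular $g(C)=e-5$, and every quadric through a general hyperplane section of $C$ lifts to a quadric through $Z$. This hyperplane section consists of $e\le8$ points in linearly general position in $\bp^4$, which are cut out as a scheme by pairs of hyperplanes. So the quadrics through $Z$ generate its ideal at the generic point. By Bertini's theorem, $Y$ is reduced along $Z$.

By adjunction, the curve section of $Z$ then meets the rest of the curve section of $Y$ in at most $2e-(2g(C)-2)=12$ points. Since $\deg\tS=18$, no other component contains $\tS$. This contradicts the choice of $Z$.
\end{proof}

\subsection{The pencil}

Let $I\subset\sho_Y$ be the ideal of $\tS$. We have an exact sequence
\[
0\longrightarrow\sho_Y\longrightarrow\mathscr{H}\!om(I,\sho_Y)\longrightarrow\omega_{\tS}\longrightarrow0 .
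\]
The holomorphic $2$-form $\sigma$ therefore lifts to an element $\varphi\in\Hom(I,\sho_Y)$. For small $t$, the map $1+t\varphi:I\to\sho_Y$ is injective, and its cokernels form a flat deformation $\tS_t$ of $\tS$. The two $(-1)$-curves deform. So $\tS_t$ is again a two-pointed K3 surface of genus $23$, blown up and embedded in the same way.

On $Z$, the element $\varphi$ is a rational function with a simple pole along $\tS$, and $\tS_t$ is its fibre over $-1/t$. A generator $\Omega$ of $\omega_Y$ has no zeros on $Z^\nu$, by Lemma \ref{lem:residue}. The residue of $\Omega/(1+t\varphi)$ is holomorphic on $\tS_t$, by the exact sequence above applied to $\tS_t$. In view of Lemma \ref{lem:CY}, the next statement shows that we have constructed a Calabi--Yau pencil.

\begin{proposition}\label{prop:moves23}
The map from the $t$-line to $\M_{23}$ is nonconstant.
\end{proposition}

\begin{proof}
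Suppose that it is constant. As $\Aut(S)$ is trivial, $Z$ is birational to $S\times\bp^1$. Let $\rho:Z^\nu\dashrightarrow S$ be the projection. Since $\Omega$ has no zeros, the equation
\begin{equation}\label{eq:field}
\iota_v\Omega=\rho^*\sigma
\end{equation}
defines a nonzero regular vector field $v$ on $Z^\nu$, tangent to the fibres of $\rho$.

As $Z^\nu$ has irregularity zero, the algebraic group $G$ generated by $v$ preserves $H$. By \eqref{eq:linnormal}, it acts linearly on $\bp^7$. It is the product of a torus and at most one copy of $\bg_a$, and its orbits are curves. So $G$ is $\bg_m$ or $\bg_a$, and $\tS\times G\to Z$ is birational.

\emph{The case $G=\bg_m$.} Suppose that $\rho$ contracts a prime divisor $B\subset Z^\nu$ to a point. Then $\rho^*\sigma$ vanishes along $B$, and so does $v$ by \eqref{eq:field}. Linearizing the action at a general point of $B$ shows that $B$ meets the closure of a general orbit. So $B$ dominates $S$, a contradiction. Thus $\rho$ contracts no divisor to a point.

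Let $v_0,\dots,v_7$ be a basis of $V$ of weights $w_0\le\dots\le w_7$. Let $s_i\in H^0(S,h)$ be the corresponding sections, whose divisors $C_i$ are distinct integral curves. If $\tau$ is the coordinate on $G$, then $v_1/v_i=\tau^{w_1-w_i}\rho^*(s_1/s_i)$ on $Z$.

Let $B$ be a divisor dominating $C_1$. Taking $i=0$ or $i=7$ according to the sign of $\ord_B\tau$, we find $\ord_B(v_1/v_i)\ge\ord_B\rho^*C_1$. Therefore $\rho^*C_1\le\operatorname{div}(v_1)$. On a general curve section of $Z^\nu$, the left side has degree at least $h^2=44$ and the right side has degree at most $16$. This is absurd.

\emph{The case $G=\bg_a$.} By \eqref{eq:field}, the pullback of $\Omega$ to $\tS\times G$ vanishes along $E_x\times G$ and $E_y\times G$. These divisors must therefore be contracted in $Z$. So $G$ preserves $E_x$ and $E_y$, and hence also $V'$ and $V''$.

If $G$ acts trivially on $V''$, then its orbits are lines through a point of $E_y$. So $Z$ is the cone over a birational inner projection of $\tS$, and has degree $17>16$.

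Otherwise $V''\simeq H^0(\sho_{E_x}(5))$ is a single Jordan block, with basis $v_0,\dots,v_5$ and $v_0$ invariant. The quadrics containing $Z$ form a $G$-submodule, of dimension at least $4$, of $J\oplus(V''\otimes V')$. Here $J\simeq\Sym^6\bc^2\oplus\Sym^2\bc^2$ is the space of quadrics containing the rational normal quintic $E_x$ in its span.

The kernel of the projection of this submodule to $\Sym^2\bc^2$ is nonzero, so it contains a nonzero invariant $Q$. The component of $Q$ in $J$ is a multiple of $v_0v_2-v_1^2$, for a suitable scaling of the basis. Its component in $V''\otimes V'$ lies in $\langle v_0,v_1\rangle\otimes V'$, because $\dim V'=2$. So $Q$ lies in the ideal $(v_0,v_1)$, contradicting \eqref{eq:rank}.
\end{proof}

We write $E_8$ as the set of vectors of $\bz^8\cup(\bz+\frac12)^8$ with even sum, with standard basis $e_i$ of $\bz^8$. Put
\[
l=(0,0,1,1,1,1,2,6),\qquad l'=\tfrac12(1,1,1,1,1,1,7,11).
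\]
Both vectors have norm $44$. The roots orthogonal to them form the systems $A_3+A_2+A_1$ and $A_6$. So $\Phi_l$ has weight $22$ and $\Phi_{l'}$ has weight $33$.

\begin{proposition}\label{prop:ruling23}
The pencils $(\tS_t)$ form a ruling of $\cS^2$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:effective} to $\Phi_l$ and to a smooth model $X$ of $\cS^2$. Together with \eqref{eq:degree}, it shows that a Calabi--Yau pencil through a very general point has anticanonical degree at most $2$. Such a curve is free, so it does not deform with this point fixed. Hence our pencil does not depend on the general choice of $W_0\subset W$. The pencil attached to $(\tS_t,W_0)$ is the one attached to $(\tS,W_0)$, because the two ideals are isomorphic. So the pencils are the fibres of a rational map.
\end{proof}

\begin{remark}
In particular, the moduli space of two-pointed K3 surfaces of genus $23$ is uniruled. This is sharp: by \cite[Theorem 1.1]{Ma}, the cusp form $\Phi_l$ is a canonical form on the three-pointed space.
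\end{remark}

\subsection{Elliptic curves of degree nine}

\begin{lemma}\label{lem:horizontal23}
There is a horizontal divisor $D\subset\M_{23}$ whose very general point has Picard group $\bz h\oplus\bz f$, with $f^2=0$ and $h\cdot f=9$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{prop:count} to $\Phi_l$. Here $\varepsilon=1$, so all $n_p$ vanish. Since $\Phi_{l'}$ has larger weight, there is a point $p$ with $\ord_p\Phi_{l'}>\ord_p\Phi_l$. By part (ii), it lies over a horizontal divisor $D$ on which $\Phi_{l'}$ vanishes and $\Phi_l$ does not.

Replacing $(\beta,v)$ by $\pm(\beta+jh,v+jl)$ in \eqref{eq:zeros}, we may assume that $r=\beta\cdot h$ satisfies $0\le r\le22$. The discriminant $r^2-44\beta^2$ lies in $(0,88]$, so $r$ determines $\beta^2$ and $v^2$. The value $r=0$ gives $\N$. The following vectors, listed in increasing order of $v\cdot l$, show that all other values except possibly $9,13,16$ occur for $\Phi_l$.
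\[
\begin{array}{cll}
\toprule
v^2&v\cdot l&v\\
\midrule
2&1,\dots,8&e_1+e_3,\ e_1+e_7,\ e_3+e_7,\ e_8-e_7,\ e_8-e_3,\ e_8+e_1,\ e_8+e_3,\ e_8+e_7\\
4&10,11,12&e_5+e_6+e_7+e_8,\ \ \frac12(1,1,-1,1,1,1,1,3),\ \ 2e_8\\
6&14,15&e_1+e_7+2e_8,\ \ e_6+e_7+2e_8\\
8&17,18&e_4+e_5+e_6+e_7+2e_8,\ \ \frac12(1,1,1,1,1,1,1,5)\\
10&19,20&e_6+3e_8,\ \ e_7+3e_8\\
12&21,22&e_1+e_6+e_7+3e_8,\ \ e_5+e_6+e_7+3e_8\\
\bottomrule
\end{array}
\]
The values $r=13,16$ require $v^2=4,6$. They do not occur for $\Phi_{l'}$, because the maximum of $v\cdot l'$ is then $11,15$ respectively.

So $D$ corresponds to $r=9$ and $\beta^2=0$, with discriminant $81$. The lattice $\langle h,\beta\rangle$ is primitive, since $\Phi_l$ vanishes on all divisors of discriminant less than $80$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $g=23$]
Let $S$ be very general in $D$, and put $a=h-2f$. Then $(ia+jf)^2=2i(4i+9j)$. So $S$ has no $(-2)$-curve, and it has two elliptic pencils, $f$ and $9a-4f$. By Saint-Donat's theorem \cite{SD}, the class $a$ embeds $S$ as an intersection of three quadrics in $\bp^5$.

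The fibres of $|f|$ have degree $9$. They lie on no further quadric, because $(2a-f)^2=-4$ and $S$ has no negative curve. So a general pointed surface of $\cS|_D$ is recovered from a pointed elliptic curve of degree $9$ in $\bp^5$.

Such pointed curves form an irreducible unirational family: they are given by an elliptic curve with origin $o$, a point, and six sections of $\sho(9o)$. Lying on exactly three quadrics with smooth intersection is an open condition. Hence $\cS|_D$ is unirational.

Each of the two elliptic fibrations defines a rational self-map of $\cS|_D$ over $D$. On a fibre on which $h$ has degree $n$, it is given by $p\mapsto(n+1)p-h$. The orbit of a very general point under these two maps is dense in its surface. Indeed, its closure contains a fibre of the first fibration, and then all fibres of the second.

So the graphs of the composites of these maps have a dense union in $\cS^2|_D$, and each graph is birational to $\cS|_D$. By Lemma \ref{lem:sweep}, the universal surface $\cS$ is unirational, and so is $\M_{23}$.
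\end{proof}

\section{Genus 25 and the Lagrangian Grassmannian}\label{sec:25}

Let $(S,h)$ be very general with $h^2=48$. Slopes are normalized by $\mu(\sho(h))=1$. Let $F$ be the stable sheaf with Mukai vector $(5,h,5)$, and put $A=H^0(F)$. The moduli space $S'=M_S(4,h,6)$ is a K3 surface with $\Pic(S')=\bz h'$ and $h'^2=12$. It is not a fine moduli space, because $(4,h,6)$ has even pairing with every algebraic Mukai vector.

For $y\in S'$, let $E_y$ be the corresponding sheaf and $P_y=\Hom(F,E_y)$. We drop the index $y$ when it is fixed.

\subsection{Vector bundles and degeneracy loci}

Stable sheaves with Mukai vector $(5,h,5)$, $(4,h,6)$ or $(6,h,4)$ are locally free, by Mukai's inequality $v^2\ge-2$ for the double dual. The next lemma is of a standard type, see \cite{Yos} and \cite[Section 6]{Meng21}.

\begin{lemma}\label{lem:evaluation}
Let $(G,T)$ be $(F,E)$, or $(\sho,T)$ with $T$ one of the bundles above. Then $\dim\Hom(G,T)=\chi(G,T)$, and $\Hom(G,T)\otimes G\to T$ is surjective with stable kernel. In particular $\dim A=h^0(E)=10$ and $\dim P=2$.
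\end{lemma}

\begin{proof}
Put $\chi=\chi(G,T)$. Stability gives $\Ext^2(G,T)=0$, so $\dim\Hom(G,T)\ge\chi$. Take a subspace of dimension $n=\chi$ or $\chi+1$. Comparing slopes shows that the cokernel of $G^n\to T$ has finite length $\ell$.

A destabilizing subsheaf of the kernel would have slope at least $\mu(G)$. Its saturation would be a sum of copies of $G$, which is impossible. So the kernel is stable. Its Mukai vector $nv(G)-v(T)+(0,0,\ell)$ has square less than $-2$, unless $n=\chi$ and $\ell=0$.
\end{proof}

The spaces $P_y$ form a twisted bundle $\cP$ of rank two on $S'$. It is spherical, being a Fourier--Mukai transform of $F$. Since $S'$ is not fine,
\begin{equation}\label{eq:nosection}
\text{the conic bundle }\bp(\cP)\to S'\text{ has no rational section.}
\end{equation}

Every nonzero $u\in P$ is generically surjective by stability, and fits into an exact sequence
\begin{equation}\label{eq:su}
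0\longrightarrow\sho\xrightarrow{\ s_u\ }F\xrightarrow{\ u\ }E\longrightarrow Q_u\longrightarrow0,\qquad\length Q_u=2 .
\end{equation}
The section $s_u=\Lambda^4u$ has degree $4$ in $u$, and its zero scheme $\xi_u$ has length $2$. Since $E=(F/s_u)^{**}$, the map $(y,[u])\mapsto[s_u]$ is injective. Its image is a threefold $\Theta\subset\bp(A)$.

Let $C_y\subset S$ be the union of the $\xi_u$, and let $U_y\subset A$ be the span of the $s_u$. If $x\notin C_y$, then all nonzero members of the pencil $F_x\to E_x$ are surjective. By Kronecker's normal form, the points $[s_u(x)]$ form a rational normal quartic $R_y(x)\subset\bp(F_x)$. In particular, $U_y\to F_x$ is an isomorphism for $x\notin C_y$. We also note that
\begin{equation}\label{eq:five}
\text{any five independent sections of $F$ are independent at a general point.}
\end{equation}
Otherwise they would generate a subsheaf of smaller rank, which is trivial by stability.

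The kernel of $A\otimes\sho\to F$ is $F^*$, by Lemma \ref{lem:evaluation}. Dualizing gives a nondegenerate bilinear form on $A$, unique up to scalar, for which the spaces $\Lambda_x=H^0(F\otimes I_x)$ are isotropic. It is symmetric or skew, by uniqueness. It is not symmetric, because the Pl\"ucker class of a spinor variety is divisible by $2$. We obtain a morphism $S\to\LG=\LG(5,A)$.

This morphism is an embedding. Indeed, if a section $s$ vanishes on a scheme of length $2$, then Mukai's inequality gives $(F/s)^{**}\in S'$, so that $[s]\in\Theta$. A contracted scheme of length $2$ would thus give a $\bp^4$ inside the threefold $\Theta$.

The skew forms on $P$ and $A$ make $P\otimes A$ a quadratic space of dimension $20$.

\begin{proposition}\label{prop:isotropic}
The kernel $B_y$ of $P\otimes A\to H^0(E)$ is a maximal isotropic subspace. The intersections $(P\otimes\Lambda_x)\cap B_y$ are the fibres of a bundle isomorphic to $E^*$, and they span $B_y$.
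\end{proposition}

\begin{proof}
Put $E'=\ker(P\otimes F\to E)$ and $E''=\ker(H^0(E)\otimes\sho\to E)^*$. By Lemma \ref{lem:evaluation}, both lie in $M_S(6,h,4)$. The same lemma gives $\Hom(E',F)=P^*$, and shows that $B_y=H^0(E')$ has dimension $10$.

Each of $E',E''$ determines $E$. So they define two isomorphisms $S'\to M_S(6,h,4)$. These coincide because $\Aut(S')$ is trivial, and thus $E'\simeq E''$.

The multiplication map $P\otimes F^*\to H^0(E)\otimes\sho$ lands in $E''^*$. It gives an isomorphism $P\to\Hom(E',F)=P^*$, canonical up to scalar, and hence an automorphism of $\bp(\cP)$ over $S'$. This automorphism is the identity, since $\cP$ is simple and $\Pic(S')$ is torsion free.

Therefore the multiplication map is the transpose of $E'\to P\otimes F$, with respect to the quadratic form. Its kernel at $x$, which is $(P\otimes\Lambda_x)\cap B_y$, thus consists of the linear forms on $P\otimes A$ that factor through $E_x$. These forms span $B_y^\perp$. So $B_y^\perp\subset B_y$, and the two spaces have the same dimension.
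\end{proof}

Since $u\otimes s_u\in B_y$ for all $u$, it follows that $U_y$ is Lagrangian. We now define
\[
\Sigma_y=\{\Lambda\in\LG:\ \dim\bigl((P_y\otimes\Lambda)\cap B_y\bigr)\ge4\}\ \supset\ S .
\]
This is the preimage of a Schubert variety of codimension $6$ in the spinor variety of $P\otimes A$. That Schubert variety is locally defined by Pfaffians of a generic skew matrix, so it is Gorenstein.

Where the intersection is a bundle $\cK$ of rank $4$, the Schubert variety is smooth, with normal bundle $\Lambda^2\cK^*$. Here $\det\cK^*$ is the spinor class, which pulls back to the Pl\"ucker class $H$ of $\LG$. Thus the relative dualizing sheaf of the Schubert variety in the spinor variety pulls back to $3H$, while $K_{\LG}=-6H$.

Along $S$, the differential of the equations of $\Sigma_y$ is
\[
\delta_y:T_{\LG}|_S=\Sym^2F\longrightarrow\Lambda^2E,\qquad f^2\longmapsto u_1(f)\wedge u_2(f),
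\]
where $u_1,u_2$ is a basis of $P$. For $x\notin C_y$, its transpose identifies $\Lambda^2E_x^*$ with the space of quadrics containing $R_y(x)$.

\subsection{Transversality}

Let $y_1,y_2\in S'$ be very general. We replace the index $y_i$ by $i$, and put $Y=\Sigma_1\cap\Sigma_2$. Let $N$ be the normal bundle of $S$ in $\LG$. It has rank $13$ and $c_1(N)=6h$.

\begin{proposition}\label{prop:transversal}
The map $\delta=(\delta_1,\delta_2):N\to\Lambda^2E_1\oplus\Lambda^2E_2$ fails to be surjective exactly on a finite nonempty set $\Xi\subset S$.
\end{proposition}

\begin{proof}
Let the image of $\delta$ have rank $q$ and first Chern class $ch$.

\emph{Step 1: $q\ge10$.} Otherwise $R_1(x)$ and $R_2(x)$ lie on a net of quadrics, for general $x$. If the base locus of the net is a curve, it is connected of degree $8$. If it contains a surface, both quartics lie on a cubic scroll, possibly a cone. In either case the two quartics meet.

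Fix a general $x$. By \eqref{eq:five}, evaluation at $x$ is injective on a general affine tangent space of $\Theta$. So $\Theta\dashrightarrow\bp(F_x)$ is generically finite. Only finitely many of the curves $R_y(x)$ therefore pass through a general point of $R_1(x)$. Since they form a two-dimensional family and all meet $R_1(x)$, they pass through a common point. This gives a rational section of $\bp(\cP)$, contradicting \eqref{eq:nosection}.

\emph{Step 2: $c$ is even.} We work over the field $k=\bc(\M_{25})$. For a Galois invariant divisor class $M$, let $o(M)\in\operatorname{Br}(k)$ be the obstruction to representing $M$ by a line bundle over $k$. It is additive in $M$, and it is killed by $\chi(\mathcal G\otimes M)$ for every sheaf $\mathcal G$ defined over $k$.

As $\cP$ is spherical, $\mathcal End_0\cP$ has $c_2=6$. So $\chi(h')=8$ and $\chi(\mathcal End_0\cP\otimes h')=18$, which gives $2o(h')=0$.

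On the other hand, $o(h)\ne0$. Otherwise $h$ would extend to a line bundle on the universal surface over the smooth moduli stack. It would then be linearized for the automorphism group of every polarized K3 surface of genus $25$. To see that this fails, let $(\bz/2)^2\subset\mathrm{PGL}_2$ act on the first factor of $\bp^1\times\bp^1$. Take the double cover defined by a general invariant form of bidegree $(4,4)$, polarized by $\sho(3,4)$. The group acts on this K3 surface of degree $48$, but the lifts of its generators to $\sho(3,4)$ anticommute.

Now $N/\ker\delta$ is defined over $k$, as a sheaf on $S\times S'\times S'$, and it is symmetric in the last two factors. So its determinant has class $(ch,ah',ah')$ for some $a$. Hence $c\,o(h)=-2a\,o(h')=0$. We also have $2o(h)=0$, because $\chi(h)=26$ and $\chi(T_S\otimes h)=28$. So $c$ is even.

\emph{Step 3.} The bundle $\Sym^2F$ is stable, of slope $2/5$. Indeed, the projective holonomy group of the Hermite--Einstein connection on $F$ is connected and irreducible. If it were smaller than $\mathrm{PU}(5)$, it would lie in $\mathrm{SO}(5)$, and $\Sym^2F$ would have a line subbundle of slope $2/5$.

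The target of $\delta$ is semistable of slope $1/2$. Hence $2q/5<c\le q/2$. With Steps 1 and 2, this leaves only $(q,c)=(12,6)$. So $\Xi$ is finite and $\ker\delta\simeq\sho_S$. Finally, $\Xi$ is nonempty, because $\chi(N)=54+20$ differs from $\chi(\sho_S)+2\chi(\Lambda^2E)=2+80$.
\end{proof}

\subsection{The pencil}

By Proposition \ref{prop:transversal}, $Y$ is a smooth threefold along $S\setminus\Xi$. Let $Z$ be its component through $S$. Apply Lemma \ref{lem:residue} to the equations of $Y$ in the product of $\LG$ with the two Schubert varieties. Since $-6H+3H+3H=0$, the residues glue to a rational $3$-form $\Omega$ without zeros on $Z^\nu$.

We next show that $S$ moves in $Z$. Near $p\in\Xi$, choose coordinates $(z,w)\in\bc^2\times\bc^{13}$ on $\LG$ with $S=\{w=0\}$. Write the equations of $Y$ as $M(z,w)w=0$, where $M$ is a $12\times13$ matrix, and let $m(z,w)$ be its vector of signed maximal minors. The equations
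\begin{equation}\label{eq:small}
w=t\,m(z,w)
\end{equation}
define a smooth threefold germ with coordinates $(z,t)$. It maps to $Y$, isomorphically near the points of $S\setminus\Xi$.

Gluing these germs to $Y$ gives a smooth threefold germ around $S$, in which $S$ has normal bundle $\ker\delta\simeq\sho_S$. Since $H^1(\sho_S)=0$, Kodaira's theorem gives a family of surfaces foliating this germ. Their images $S_t\subset Y$ all contain $\Xi$, by \eqref{eq:small}.

The tangent space to the Hilbert scheme of $Y$ at $[S]$ is $H^0(\ker\delta)=\bc$. So the $S_t$ form an algebraic family, over a smooth projective curve $B$. On a general hyperplane section of $Z$, the curve cut by $S$ lies in the smooth locus and has self-intersection zero. No other member of the family therefore passes through a general point of $S$. Thus the $S_t$ are the fibres of a rational map $Z\dashrightarrow B$. For small $t$, the form $\Omega/dt$ is holomorphic on $S_t$ outside a finite set, and hence everywhere.

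\begin{proposition}\label{prop:moves25}
The moduli of the surfaces $S_t$ vary. The resulting Calabi--Yau pencils form a ruling of $\cS^2$, which is invariant under the exchange of the factors.
\end{proposition}

\begin{proof}
For small $t$, the tautological quotient bundle and the bundles $\cK_i^*$ restrict to stable bundles on $S_t$. This gives points $y_i(t)\in M_{S_t}(4,h,6)$. By semicontinuity and Proposition \ref{prop:isotropic}, the data $(A,B_1,B_2)$ attached to $(S_t,y_1(t),y_2(t))$ are the original ones. So the second assertion follows from the first and Lemma \ref{lem:CY}.

Suppose then that $S_t\simeq S$ for general $t$. The threefold $Z$ is birational to $S\times B$; let $\rho:Z^\nu\dashrightarrow S$ be the projection.

If $g(B)>0$, a resolution of $Z$ carries a nonzero holomorphic $3$-form. As $\Omega$ has no zeros, this form is a multiple of $\Omega$, and $Z^\nu$ has canonical singularities. These are rational, so $Z^\nu\to B$ is a morphism. This is impossible, since all fibres pass through a common point over $\Xi$. Hence $B\simeq\bp^1$.

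The very general points $y_i$ lie on no rational curve, so the $y_i(t)$ are constant. Therefore $S_t=g_tS$, for elements $g_t\in\Sp(A)$ preserving each $B_i$ up to $\mathrm{GL}(P_i)$. Let $G$ be the identity component of the group of all such elements. It preserves $Y$, and the stabilizer of $S$ in $G$ is finite. So $\dim G=1$, and $\rho$ is the rational quotient of $Z$ by $G$.

The group $G$ is defined over $k'=\bc(S'\times S')$. It acts on the conics $\bp(P_i)\simeq\{[s_u]\}$, which have no $k'$-point by \eqref{eq:nosection}. There are three cases.

\emph{(a) $G=\bg_a$.} A nontrivial action on a conic would have a unique fixed point, which would be a $k'$-point. So a generator $\eta\in\mathfrak{sp}(A)=\Sym^2A$ kills $U_1$ and $U_2$, and its image lies in $U_1\cap U_2$.

For general $x$, the tensor $\eta(x)\in\Sym^2F_x$ lies in $\ker\delta_2$. So it is a Hankel matrix with respect to the curve $R_2(x)$. By Sylvester's theorem, the image of a nonzero Hankel matrix meets that curve. Hence $U_1$ contains $s_u$ for some nonzero $u\in P_2$, and $\xi_u$ is supported on $C_1$.

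By \eqref{eq:su}, the class $c_2(E_{y})-c_2(F)\in\mathrm{CH}_0(S)$ is then supported on the fixed curve $C_1$, for very general $y$. By Mumford's theorem, the correspondence $y\mapsto c_2(E_y)$ annihilates the $2$-form $\sigma$ of $S$. This is absurd, since it maps $\sigma$ to the symplectic form of $S'$.

\smallskip
In the two remaining cases $G$ is a torus. Let $\overline S$ be the GIT quotient of $Z^\nu$ for a linearization close to the highest weight in $\Lambda^5A$. It is a normal projective surface, birational to $S$, and a geometric quotient of an open subset of $Z^\nu$. We show in each case that $S\dashrightarrow\overline S$ is not a morphism.

\emph{(b) $G$ is a torus acting nontrivially on one of the conics,} say $\bp(P_1)$. Then $G$ is not split over $k'$, so its character $\det U_1$ is trivial. The weights on $U_1$ and on $A/U_1$ are therefore $w\cdot(-2,-1,0,1,2)$, with $w\ne0$. The highest weight space in $\Lambda^5A$ has dimension $2$ and consists of decomposable vectors. By \eqref{eq:five}, it cuts out a pencil in $|h|$. This pencil has base points on $S$, but none on $\overline S$.

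\emph{(c) $G$ is a torus acting trivially on both conics.} Then $A=U_1\oplus U^-$ is a sum of two eigenspaces, and $G$ acts by homotheties on the affine space of Lagrangians transversal to $U_1$. Let $\alpha:U_1\otimes\sho\to F$ and $\beta:U^-\otimes\sho\to F$ be the evaluation maps. The entries of $\operatorname{adj}(\alpha)\beta$ span a subsystem of $|h|$ without fixed curve, which has no base point on $\overline S$. On $S$ it has a base point wherever $\alpha$ has corank at least $2$.

Such a point exists. Otherwise $\ker\alpha$ would define a morphism from the integral curve $\{\det\alpha=0\}\in|h|$ to $\bp(P_1)$, with fibres contained in the $\xi_u$. It would have degree at most $2$, contradicting the very ampleness of the canonical bundle of this curve.

\smallskip
In both cases, Zariski's main theorem gives a curve in $\overline S$ that is contracted in $S$. So $\rho$ contracts a divisor of $Z^\nu$ to a point, and $\rho^*\sigma$ vanishes along this divisor.

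On the other hand, by \eqref{eq:five} the general orbit has its two limits in the extreme weight spaces, which are lines or points. So $G$ fixes no divisor of $Z^\nu$ pointwise. If $v$ is the vector field generating $G$, then $\iota_v\Omega$ has no zeros. The rational function $\rho^*\sigma/\iota_v\Omega$ has no poles, and is therefore constant. So $\rho^*\sigma$ has no zeros, a contradiction.
\end{proof}

\subsection{The nodal divisor}

\begin{lemma}\label{lem:horizontal25}
The nodal divisor $\N\subset\M_{25}$ is horizontal.
\end{lemma}

\begin{proof}
The vector $l=\frac12(1,1,1,1,1,3,3,13)$ is primitive of norm $48$, and the roots orthogonal to it form the system $A_4+A_1$. So $\Phi_l$ has weight $23$, and Proposition \ref{prop:count} applies with $\varepsilon=2$ and $\sum n_p=2$.

By part (i) and \eqref{eq:degree}, we have $\deg\lambda\ge1$, so that $\sum_p\ord_p\Phi_l\ge23$. The points with $n_p>0$ contribute at most $4$ to this sum. Hence $\Phi_l$ vanishes at a point with $n_p=0$, and part (ii) applies.
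\end{proof}

A very general point of $\N$ is a surface $S$ with $\Pic(S)=\bz h\oplus\bz r$, where $r$ is a $(-2)$-curve orthogonal to $h$. The corresponding fibre $S'$ of $\cS|_\N$ has $H^2(S',\bz)=v^\perp/v$ for $v=(4,h,6)$. So $\Pic(S')=\bz h'\oplus\bz r'\simeq\langle12\rangle\oplus\langle-2\rangle$.

\begin{proposition}\label{prop:nodal}
The variety $\cS|_\N$ is unirational.
\end{proposition}

\begin{proof}
The class $h_9=h-4r$ is ample of degree $16$, and $h_9\cdot r=8$. In any decomposition of $h_9$ into two effective classes, one class is a multiple of $r$. So $(S,h_9)$ is Brill--Noether general. By Mukai's theorem \cite{Mukai}, every Brill--Noether general K3 surface of genus $9$ is a linear section $\LG(3,6)\cap\bp^9\subset\bp^{13}$. In this model $r$ is a rational normal octic, since $h^0(h_9-r)=1$.

Twisting by $\sho(-r)$ takes $(4,h,6)$ to $(4,h_9,2)$. The reflection in $v(\sho)$ and duality take this to $(2,h_9,4)$, up to sign. By the Torelli theorem, $S'\simeq M_S(2,h_9,4)$, compatibly with families.

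The dual variety of $\LG(3,6)$ is a quartic hypersurface, with ordinary quadratic singularities along the open orbit of its singular locus. Iliev and Ranestad \cite[Theorem 3.5.1]{IR} proved that, for a general linear section $S$, the space $M_S(2,h_9,4)$ is the quartic surface $\check S$ of tangent hyperplanes containing $S$. The isomorphism is unique, so it is defined over the function field of the Grassmannian of linear sections. Outside codimension two in this Grassmannian, $\check S$ has at most nodes and avoids the closed orbit of the dual space. By the Matsusaka--Mumford theorem \cite{MM}, our $S'$ is thus birational to $\check S$, over the function field of the divisor lying above $\N$.

Let $\Pi\in\check S$ be general, tangent to $\LG(3,6)$ at $\Lambda_0$. The Lagrangians transversal to $\Lambda_0$ form the affine space of symmetric $3\times3$ matrices. Its complement is cut out by a hyperplane $\Pi_0$ in the closed orbit. On this affine space, $\Pi$ has an equation $\operatorname{tr}(qM)=c$ with $q$ nondegenerate. So $X_\Pi=\Pi\cap\LG(3,6)$ is an equivariant compactification of the vector group $\bc^5$. It is singular only at $\Lambda_0$, and $\Lambda_0\notin S$ because $S$ is smooth.

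The curve $r$ is not contained in $\Pi_0$. Indeed, the hyperplanes through $r$ form a $\bp^4$, and those through $S$ form a $\bp^3\subset\bp^4$ that avoids the closed orbit. So only finitely many $\Pi_0$ contain $r$. The hyperplanes tangent at a fixed point form a linear subspace of the dual quartic, and no such subspace contains $\check S$.

Rational curves in the smooth locus of $X_\Pi$ that meet $\bc^5$ are free. So a general deformation of $r$ meets the boundary transversally, at general points. It therefore has the form
\[
M(t)=M_0+\sum_{i=1}^8\frac{M_i}{t-t_i},\qquad\operatorname{tr}(qM_0)=c,\quad\operatorname{rank}M_i=1,\quad\operatorname{tr}(qM_i)=0\quad(1\le i\le8).
\]
These curves form an irreducible unirational family. Now consider the triples consisting of a hyperplane in the $\Sp(6)$-orbit of $\Pi$, a rational normal octic from the corresponding family, and a $\bp^9$ between the two. They form an irreducible unirational variety. A general triple gives a smooth K3 surface with the class $h=h_9+4r$, together with a point of $\check S$. By the above, this variety dominates $\cS|_\N$.
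\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $g=25$]
By Lemmas \ref{lem:sweep} and \ref{lem:horizontal25}, it suffices to find infinitely many unirational divisors dominating $\N$ in the relative Hilbert square of $\cS|_\N$. The divisor of nonreduced subschemes is the projectivized relative tangent bundle of $\cS|_\N$. It is unirational by Proposition \ref{prop:nodal}. We show that its orbit under birational automorphisms over $\N$ is infinite.

The lattice $\Pic(S'^{[2]})$ has an orthogonal basis $h',r',\epsilon$, with squares $12,-2,-2$, where $2\epsilon$ is the class of the nonreduced divisor. Put
\[
a=h'-2r'-\epsilon,\qquad b=h'-r'-2\epsilon,\qquad c=h'-2r'-2\epsilon .
\]
Then $a^2=b^2=2$, $a\cdot b=4$ and $c^2=-4$, and $c$ spans $\langle a,b\rangle^\perp$. The lattice $a^\perp=\langle h'-3r',c\rangle\simeq\langle-6\rangle\oplus\langle-4\rangle$ contains no $(-2)$-class. By symmetry, neither does $b^\perp$.

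No $(-2)$-class separates $a$ from $b$. Indeed, suppose that its pairings with them were $2i$ and $-2j$, with $i,j\ge1$. Its projection to $\langle a,b\rangle$ would have square $-\frac23(i^2+4ij+j^2)<-2$, which is impossible. So $a$ and $b$ lie in the interior of the same chamber for the reflections in $(-2)$-classes. The monodromy operators $z\mapsto(z\cdot a)a-z$ and $z\mapsto(z\cdot b)b-z$ preserve this chamber.

By \cite[Section 6]{Mar}, the closure of the movable cone is one such chamber, and every Hodge monodromy operator preserving it is induced by a birational automorphism. So a conjugate of the product of the two involutions is induced by a birational automorphism $\phi$ of $S'^{[2]}$. It acts trivially on the transcendental lattice, and the monodromy over $\N$ acts trivially on the Picard lattice. Since $\phi$ is determined by its action on $H^2$, it is defined over the function field of $\N$.

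The isometry $\phi^*$ of the Picard lattice is hyperbolic, and its fixed line is spanned by a class of square $-4$. Hence the orbit of $\epsilon$ is infinite, as required.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BT} F.~Bogomolov and Y.~Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. 4 (2000).
\bibitem{Bor} R.~Borcherds, \emph{Automorphic forms on $O_{s+2,2}(\mathbb R)$ and infinite products}, Invent. Math. 120 (1995).
\bibitem{BKPS} R.~Borcherds, L.~Katzarkov, T.~Pantev and N.~Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. 7 (1998).
\bibitem{FV14} G.~Farkas and A.~Verra, \emph{The universal K3 surface of genus 14 via cubic fourfolds}, J. Math. Pures Appl. 111 (2018).
\bibitem{FV22} G.~Farkas and A.~Verra, \emph{The unirationality of the moduli space of K3 surfaces of genus 22}, Math. Ann. 380 (2021).
\bibitem{GHS} V.~Gritsenko, K.~Hulek and G.~K.~Sankaran, \emph{The Kodaira dimension of the moduli of K3 surfaces}, Invent. Math. 169 (2007).
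\bibitem{GP} M.~Gross and S.~Popescu, \emph{Calabi--Yau threefolds and moduli of abelian surfaces I}, Compositio Math. 127 (2001).
\bibitem{Huy} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.
\bibitem{IR} A.~Iliev and K.~Ranestad, \emph{Geometry of the Lagrangian Grassmannian $\LG(3,6)$ with applications to Brill--Noether loci}, Michigan Math. J. 53 (2005); numbering as in arXiv:math/0209169.
\bibitem{Lu} Y.~Lu, \emph{Rationally connectedness and O'Grady's generalized Franchetta conjecture for K3 surfaces}, arXiv:2609.36909.
\bibitem{Ma18} S.~Ma, \emph{On the Kodaira dimension of orthogonal modular varieties}, Invent. Math. 212 (2018).
\bibitem{Ma} S.~Ma, \emph{Mukai models and Borcherds products}, arXiv:1909.03946.
\bibitem{Mar} E.~Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in: Complex and differential geometry, Springer, 2011.
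\bibitem{MM} T.~Matsusaka and D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. 86 (1964).
\bibitem{Meng21} J.~Meng, \emph{Projective models of genus 21 K3 surfaces}, arXiv:2611.20018.
\bibitem{Meng15} J.~Meng, \emph{Quiver representations on K3 surfaces}, arXiv:2612.20680.
\bibitem{Mukai} S.~Mukai, \emph{New developments in the theory of Fano threefolds: vector bundle method and moduli problems}, Sugaku Expositions 15 (2002).
\bibitem{Nuer} H.~Nuer, \emph{Unirationality of moduli spaces of special cubic fourfolds and K3 surfaces}, Algebr. Geom. 4 (2017).
\bibitem{OG} K.~O'Grady, \emph{Moduli of sheaves and the Chow group of K3 surfaces}, J. Math. Pures Appl. 100 (2013).
\bibitem{SD} B.~Saint-Donat, \emph{Projective models of K3 surfaces}, Amer. J. Math. 96 (1974).
\bibitem{Yos} K.~Yoshioka, \emph{Some examples of Mukai's reflections on K3 surfaces}, J. Reine Angew. Math. 515 (1999).
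\end{thebibliography}

\end{document}
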